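\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\dV}{\,\mathrm{d}V}
\newcommand{\ui}{\mathsf{i}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

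\begin{document}

\title[The Jancovici--Lebowitz--Manificat law for random zeros]{Positive line bundles on K\"ahler manifolds: Bergman kernels and the Jancovici--Lebowitz--Manificat law for random zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the probability, on the logarithmic scale and with the exact constant, that the zero divisor of a Gaussian holomorphic section has too much or too little volume in a smooth domain. The result holds in every dimension, for every deviation that is large compared with the standard deviation and small compared with the mean. The cost is the area of the boundary times a universal convex function, which is quadratic at zero and cubic at infinity. For the Gaussian entire function this gives the sharp Jancovici--Lebowitz--Manificat law in the whole range $1/2<\alpha<2$.
\end{abstract}

\keywords{Bergman kernel; random zeros; Gaussian entire function; moderate deviations; large deviations; semi-classical limit}

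\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine the large fluctuations of the zeros of Gaussian holomorphic sections, for high tensor powers of a positive line bundle, at all scales between the central limit theorem and the macroscopic large deviations.

The problem comes from statistical mechanics. For the two-dimensional Coulomb gas, Jancovici, Lebowitz and Manificat \cite{JLM} predicted that the charge in a disc of large radius $r$ differs from its mean by $r^\alpha$ with probability $\exp(-r^{\gamma+o(1)})$, where $\gamma=2\alpha-1$ for $\frac12<\alpha\leqslant1$, $\gamma=3\alpha-2$ for $1\leqslant\alpha\leqslant2$, and $\gamma=2\alpha$ for $\alpha\geqslant2$. For discs in the Ginibre ensemble the count is a sum of independent variables, and precise results are available; see Fenzl and Lambert \cite{FL}.

The zeros of the Gaussian entire function have no such independence. After the work of Sodin and Tsirelson \cite{ST} and of Krishnapur \cite{Kr}, Nazarov, Sodin and Volberg \cite{NSV} proved that they obey the same law, with an error $o(1)$ in the exponent $\gamma$. Ghosh and Nishry \cite{GN} then found the constant in front of $r^{3\alpha-2}$ for $\frac43<\alpha<2$. The value $\frac43$ is where $r^{3\alpha-2}$ meets $r^2$, the total number of zeros in the disc. To our knowledge the sharp law has remained open for $\frac12<\alpha\leqslant\frac43$, as well as for domains of other shapes and in higher dimension. For smooth linear statistics, moderate deviations were obtained by Tsirelson \cite{Ts}.

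For sections of line bundles, the two ends of the range are understood. Shiffman and Zelditch \cite{SZ} computed the variance of the volume of the zeros in a domain, extending a formula of Forrester and Honner \cite{FH}. For the corresponding central limit theorem we refer to the recent work of Guo \cite{Guo}. Deviations comparable to the mean were studied by Shiffman, Zelditch and Zrebiec \cite{SZZ}, by Zeitouni and Zelditch \cite{ZZ}, and, for semipositive line bundles on punctured Riemann surfaces, by Liu and Zielinski \cite{LZ}.

Like \cite{LZ}, we use kernel estimates which rest on the analytic localization of Ma and Marinescu \cite{MM07}. One localizes the Bergman kernel, rescales it to a model on the tangent space, and reads the statistics of the zeros from the normalized kernel. We work in a layer around the boundary of the domain, both with the given metric and with metrics deformed inside that layer. The aim is to make every error term proportional to the volume of the layer.

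The main new tool is an inequality for negative exponential moments of $\log|\bS_p|$, Proposition \ref{prop:det}. It is proved by evaluating the section at the points of a determinantal process which lives in the layer. Bounding such probabilities by a covariance determinant is an idea that we take from Nishry \cite{Ni}. The link between Gram determinants, determinantal processes and the Monge--Amp\`ere energy is due to Berman and Boucksom \cite{BB, Be}. Splitting the boundary into almost independent pieces is also the strategy of \cite{NSV, Ts}.

We now describe the setting and state the results.

\subsection{Gaussian holomorphic sections and the volume of their zeros}\label{ss:setting}

Let $(L,h)\to X$ be a Hermitian holomorphic line bundle of one of the following kinds, with $n=\dim_\C X\geqslant1$.
\begin{enumerate}
\item[(C)] $X$ is compact and connected, $(L,h)$ is positive, and $p$ runs through $\mathbb N$.
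\item[(F)] $X=\C^n$, $L$ is trivial, $|1|_h^2=e^{-|z|^2}$, and $p$ runs through $\R_{>0}$.
\end{enumerate}
If $e$ is a local holomorphic frame and $|e|_h^2=e^{-\varphi}$, we put $\omega=\frac{\ui}{2}\partial\overline\partial\varphi$. Let $g$ be the Riemannian metric of $\omega$. In case (F) it is the Euclidean metric.

Let $\{S_j^p\}$ be an orthonormal basis of the space $\mathcal H_p$ of square-integrable holomorphic sections of $L^p$, and let $\{a_j\}$ be independent standard complex Gaussian variables. The Gaussian holomorphic section is $\bS_p=\sum_j a_jS^p_j$. In case (F) the series converges locally uniformly almost surely. For a Borel set $W$, put
\[
\cN_p(W)=p^{n-1}\Vol_{2n-2}\big(\Div(\bS_p)\cap W\big).
\]
For $n=1$ this is the number of zeros in $W$.

Fix a relatively compact open set $U\subset X$ with smooth nonempty boundary $\Sigma$, and set
\begin{equation}
Y_p=\cN_p(U)-\E[\cN_p(U)],\qquad A_p=p^{\,n-1/2}\Vol_{2n-1}(\Sigma).
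\end{equation}
The mean of $\cN_p(U)$ is of order $\sqrt p\,A_p$. In case (C), by \cite[Theorem 1.4]{SZ},
\begin{equation}\label{eq:var}
\lim_{p\to\infty}\frac{\Var[Y_p]}{A_p}=\sigma_n^2:=\frac{\pi^{n-5/2}}{8}\,\zeta\Big(n+\frac12\Big).
\end{equation}

\subsection{The Jancovici--Lebowitz--Manificat law}

Our main result covers all deviations between the standard deviation and the mean. Its proof is completed in Subsection \ref{ss:main}.

\begin{theorem}[Sharp Jancovici--Lebowitz--Manificat law]\label{thm:main}
For each $n\geqslant1$ there is an even convex function $J_n:\R\to[0,\infty[\,$, vanishing only at $0$, with the following property. Let $X$, $L$, $h$, $U$ be as in Subsection \ref{ss:setting}, and let $\theta_p>0$ satisfy $\theta_p\sqrt{A_p}\to\infty$ and $\theta_p/\sqrt p\to0$. Then, for either sign,
\begin{equation}\label{eq:main}
\log\P\big(\pm Y_p\geqslant\theta_pA_p\big)=-(1+o(1))\,A_p\,J_n(\theta_p).
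\end{equation}
Moreover,
\begin{equation}\label{eq:Jasym}
J_n(\theta)\sim\frac{\theta^2}{2\sigma_n^2}\quad(\theta\to0),\qquad
J_n(\theta)\sim\frac83\,\pi^{3-n}|\theta|^3\quad(|\theta|\to\infty).
\end{equation}
\end{theorem}

Thus the geometry enters only through the area of $\Sigma$. The function $J_n$ is defined by a limit in the flat model. We do not obtain a closed formula for it at intermediate values of $\theta$.

In case (F) with $n=1$, the section $\bS_p(z)$ is a constant multiple of $f(\sqrt p\,z)$, where $f(z)=\sum_k a_kz^k/\sqrt{k!}$ is the Gaussian entire function. Taking for $U$ the unit disc and $p=r^2$, we have $A_p=2\pi r$, which gives the following.

\begin{corollary}[Gaussian entire function]\label{cor:GEF}
Let $N(r)$ be the number of zeros of $f$ in $\{|z|<r\}$, and let $a>0$. As $r\to\infty$,
\[
-\log\P\big(\pm(N(r)-r^2)\geqslant ar^\alpha\big)\sim
\begin{cases}
\dfrac{2\sqrt\pi}{\zeta(3/2)}\,a^2\,r^{2\alpha-1}, & \frac12<\alpha<1,\\[8pt]
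2\pi J_1\big(\frac a{2\pi}\big)\,r, & \alpha=1,\\[4pt]
\frac23\,a^3\,r^{3\alpha-2}, & 1<\alpha<2.
\end{cases}
\]
\end{corollary}

For $\alpha>\frac43$ the constant $\frac23$ agrees with \cite{GN}.

\subsection{The three ranges of deviations}

Theorem \ref{thm:main} is assembled from three statements, all in the setting of Subsection \ref{ss:setting}. The first is proved in Section \ref{s:cubic}.

\begin{theorem}[Cubic range]\label{thm:cubic}
If $\theta_p\to\infty$ and $\theta_p/\sqrt p\to0$, then
\[
\log\P(\pm Y_p\geqslant\theta_pA_p)=-(1+o(1))\,\tfrac83\,\pi^{3-n}\theta_p^3A_p.
\]
\end{theorem}

The other two concern $\Lambda_p(\lambda)=\log\E[e^{\lambda Y_p}]$. They are proved in Subsections \ref{ss:gauss} and \ref{ss:surface}.

\begin{theorem}[Gaussian range]\label{thm:gauss}
There are $c,C>0$ such that, for all large $p$ and all $|\lambda|\leqslant c$,
\[
\big|\Lambda_p(\lambda)-\tfrac12\lambda^2\Var[Y_p]\big|\leqslant C|\lambda|^{5/2}A_p.
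\]
\end{theorem}

\begin{theorem}[Surface range]\label{thm:surface}
For every $\lambda\in\R$, the limit $\Lambda(\lambda)=\lim_p\Lambda_p(\lambda)/A_p$ exists and is finite. The function $\Lambda$ is even and depends only on $n$. Its Legendre transform $J_n(\theta)=\sup_\lambda(\lambda\theta-\Lambda(\lambda))$ is finite, and for every $\theta>0$,
\[
\lim_{p\to\infty}A_p^{-1}\log\P(\pm Y_p\geqslant\theta A_p)=-J_n(\theta).
\]
\end{theorem}

All these statements, and their proofs, remain valid along any sequence of values of $p$ tending to infinity.

\section{Normalized Bergman kernel and first estimates on random zeros}

In this section we pass to the microscopic scale and express $Y_p$ through the logarithm of the normalized section. We then use the decay of the Bergman kernel to bound expectations of products.

\subsection{Rescaled geometry and the Poincar\'e--Lelong formula}

From now on distances, volumes, norms of tensors, the Laplacian $\Delta=\operatorname{div}\nabla$ and the $L^2$ product all refer to the metric $pg$, and $\omega$ denotes its K\"ahler form. This only multiplies $\bS_p$ by a constant. We put $R=\sqrt p$ and usually drop the index $p$. Then $\cN$ is the volume measure of the zero divisor and $A$ is the area of $\Sigma$. We write $|W|$ for the volume of $W$. The parameter $p$ is always large, and constants do not depend on it.

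Let $B(x,y)$ be the Bergman kernel of $\mathcal H_p$, which is the covariance of $\bS$, and let $B(x)=B(x,x)$. We use three facts. In case (C) they follow from \cite[Theorems 4.1.1 and 4.2.1]{MM07} and \cite[Theorem 1]{MM15}. In case (F) the kernel is explicit.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\|B-\pi^{-n}\|_{\mathscr C^2(X)}=O(R^{-2})$ for the function $B(x)$.
\item\label{K2} $|\nabla_x^k\nabla_y^lB(x,y)|\leqslant Ce^{-c\dist(x,y)}$ for $k,l\leqslant1$.
\item\label{K3} In holomorphic normal coordinates and a normal frame at a point, the kernel converges in $\mathscr C^\infty_{\rm loc}$ to $\pi^{-n}e^{z\cdot\overline{z'}}$, uniformly in the point.
\end{enumerate}

Set
\[
\xi=\bS/\sqrt B,\qquad v=\log|\xi|^2,\qquad v^\pm=\max(\pm v,0).
\]
At each point $\xi$ is a standard complex Gaussian variable, so $\E[v]$ is constant. The Poincar\'e--Lelong formula reads $4\pi\,\mathrm d\cN=(\Delta v+\Delta\log B+4n)\dV$. Hence
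\begin{equation}\label{eq:PL}
\mathrm d\widetilde\cN:=\mathrm d\cN-\E[\mathrm d\cN]=\tfrac1{4\pi}\Delta v\dV,\qquad \E[\mathrm d\cN]\leqslant C\dV.
\end{equation}

Let $t$ be the signed distance to $\Sigma$, negative in $U$. It is smooth on a collar $\{|t|\leqslant cR\}$, where $|\nabla^kt|\leqslant C_kR^{1-k}$, and its level sets have area $(1+O(|t|/R))A$. A \emph{step} is a smooth function $\phi$ of $t$, with values in $[0,1]$, equal to $1$ near the inner end of the collar and to $0$ near the outer end. By \eqref{eq:PL}, for every step,
\begin{equation}\label{eq:step}
Y=\frac1{4\pi}\int v\,\Delta\phi\dV+\int(\mathbf 1_{\{t<0\}}-\phi)\,\mathrm d\widetilde\cN.
\end{equation}
We use $Y$ only through this formula. It is unchanged when $(t,Y,\phi)$ is replaced by $(-t,-Y,1-\phi)$, so it suffices to treat the upper tail.

For $n\geqslant2$, the positivity of $\cN$ is not enough for the sharp constant. We need the positivity of the zero current in the complex normal direction.

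\begin{lemma}\label{lm:normal}
Let $0\leqslant\Psi\in\mathscr C_c^\infty(\R)$ and $x_0\in\R$ be fixed, let $1\leqslant w=o(R)$, and put $x=t/w+x_0$. Then
\[
0\leqslant(4+o(1))\,wA\int_\R\Psi+\frac1{w^2}\int v\,\Psi''(x)\dV+\frac{C_\Psi}{wR}\int_{\supp\Psi(x)}|v|\dV.
\]
\end{lemma}

\begin{proof}
Let $\nu=\nabla t$, let $\nu'$ be its image under the complex structure, and put $\Pi=\nu\otimes\nu+\nu'\otimes\nu'$. Since the metric is K\"ahler,
\[
\Delta_\nu f:=\langle\nabla^2f,\Pi\rangle=2\ui\,\partial\overline\partial f(\nu,\nu').
\]
Locally $v+\log B+p\varphi$ is plurisubharmonic, and $\Delta_\nu(p\varphi)=4$. By \ref{K1}, $\Delta_\nu v+4+O(R^{-2})\geqslant0$ as a distribution. Test this against $\Psi(x)$. As $\nabla^k\Pi=O(R^{-k})$, the formal adjoint satisfies $\Delta_\nu^*(\Psi(x))=w^{-2}(\Psi''(x)+O(w/R))$.
\end{proof}

\subsection{Well-separated points}

\begin{lemma}\label{lm:sparse}
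There is $r_0>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $x_1,\dots,x_k$ are at mutual distance at least $r_0$, then the covariance matrix of the jets $\mathbf j_i=(\bS(x_i),\nabla\bS(x_i))\in\C^{n+1}$, in unitary frames, lies between $c\,\mathrm{Id}$ and $C\,\mathrm{Id}$. Consequently, for measurable $F_i\geqslant0$,
\[
\E\Big[\prod_iF_i(\mathbf j_i)\Big]\leqslant\prod_i\Big(C\int_{\C^{n+1}}F_i(y)e^{-c|y|^2}\mathrm dy\Big).
\]
\item If the open sets $W_1,\dots,W_k$ are at mutual distance at least $r_0$, then
\[
\E\Big[\prod_i\cN(W_i)\Big]\leqslant\prod_i\big(C|W_i|\big).
\]
\end{enumerate}
The constants do not depend on $k$.
\end{lemma}

\begin{proof}
By \ref{K3}, the diagonal blocks of the covariance matrix are close to $\pi^{-n}\mathrm{Id}$. Balls of radius $r$ have volume at most $Cr^{2n}$. So \ref{K2} and Schur's test show that the off-diagonal part has small norm when $r_0$ is large. The inequality in (i) is the resulting bound on the Gaussian density.

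The zero divisor is almost surely smooth, since the $1$-jet is nondegenerate. Therefore
\[
\cN(W)\leqslant C\liminf_{\epsilon\to0}\ \epsilon^{-2}\int_W\mathbf 1_{\{|\bS|<\epsilon\}}|\nabla\bS|^2\dV.
\]
Now (ii) follows from (i) and Fatou's lemma.
\end{proof}

Consider a family of balls of bounded radius, such that every unit ball contains a bounded number of the centers. It can be split into a bounded number of subfamilies, which we call \emph{colors}, within which the balls are at mutual distance at least $r_0$.

\begin{corollary}\label{cor:vpm}
Let $W$ be a bounded set and let $W'$ be its neighborhood of radius $1$. There is $c>0$, and for every $\kappa>0$ there is $C_\kappa$, both independent of $W$, such that
\[
\log\E\exp\Big(\kappa\int_Wv^+\dV\Big)\leqslant C_\kappa|W'|,\qquad
\log\E\exp\Big(c\int_Wv^-\dV\Big)\leqslant C|W'|.
\]
\end{corollary}

\begin{proof}
Cover $W$ by at most $C|W'|$ unit balls with $1$-separated centers. Apply H\"older's inequality over the colors, Jensen's inequality in each ball, and then Lemma \ref{lm:sparse}(i). The functions $\max(1,|y|)^{\kappa'}$, for any $\kappa'>0$, and $\max(1,|y|^{-1})$ are integrable against a Gaussian density on $\C$.
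\end{proof}

\section{Bergman kernels of deformed metrics}

In this section we deform the Hermitian metric inside a thin layer. We compute the leading term of the new Bergman kernel and prove the determinantal inequality. As a first application, we bound all exponential moments of $v$ along $\Sigma$.

\subsection{Leading term of the Bergman kernel function}

Let $u\leqslant0$ be smooth with compact support. Put $\omega_u=\omega+\frac\ui2\partial\overline\partial u$ and
\[
B^u(x)=\sup_{0\neq s\in\mathcal H_p}\frac{|s(x)|^2e^{-u(x)}}{\int|s|^2e^{-u}\dV}.
\]
The Toeplitz operator $T_u$ with symbol $e^{-u}-1$ is nonnegative and of trace class. We set $\cL(u)=\log\det(1+T_u)\geqslant0$. Differentiating along the ray $\tau u$ gives
\begin{equation}\label{eq:L}
\cL(u)=\int_0^1\!\int(-u)\,B^{\tau u}\dV\,\mathrm d\tau.
\end{equation}

The next lemma is Tian's peak section argument \cite{Ti}, with the uniformity that we need.

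\begin{lemma}\label{lm:tian}
Given $M,\epsilon>0$, there is $w_0$ with the following property. If $w_0\leqslant w\leqslant R$, $\omega_u\geqslant\omega/M$, and $|\nabla^ku|\leqslant Mw^{2-k}$ for $k=1,2,3$, then
\[
\big|\pi^nB^u-\omega_u^n/\omega^n\big|\leqslant\epsilon\quad\text{on }X.
\]
\end{lemma}

\begin{proof}
Take holomorphic normal coordinates $z$ at $x$. Absorb the pluriharmonic part of the $2$-jet of the weight into the frame $e$ of $L^p$. Then
\[
|e|^2e^{-u}=\exp\big(-q(z)+O(|z|^3/w)\big),
\]
where $q$ is the Hermitian form of $\omega_u(x)$. On the ball $|z|\leqslant w^{1/4}$ the error tends to $0$ as $w\to\infty$, and the volume form is $1+o(1)$ times the Euclidean one. The mean value inequality on this ball gives the upper bound, because $\int_{\C^n}e^{-q}=\pi^n/\det q$.

For the lower bound, multiply $e$ by a cutoff function supported in the ball and equal to $1$ on the ball of half the radius. The $\overline\partial$ of the product has norm $O(e^{-cw^{1/2}})$. The Ricci curvature is $O(R^{-2})$ and $\omega_u\geqslant\omega/M$, so the H\"ormander--Demailly estimate \cite{De} provides a correction with norm of the same order. The correction is holomorphic near $x$, so its value at $x$ is also $O(e^{-cw^{1/2}})$. The corrected section gives the lower bound.
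\end{proof}

\subsection{A determinantal inequality}

\begin{proposition}\label{prop:det}
Let $u$ be as above, put $\mu=(1-e^u)B^u$, and let $0<\beta<1$. Then
\[
\log\E\exp\int(\beta v^--2v^+)\,\mu\dV\leqslant\int\big(-u-\log B^u+C_\beta\big)\,\mu\dV-\cL(u),
\]
where $C_\beta$ does not depend on $u$.
\end{proposition}

\begin{proof}
Put $f=e^{-u}-1$. For a finite configuration $\mathbf x=(x_1,\dots,x_k)$, let $\mathcal D(\mathbf x)=\det[B(x_i,x_j)]$, computed in unit frames. By Fredholm's expansion of $\det(1+T_u)$, the functions
\[
\mathsf p(\mathbf x)=e^{-\cL(u)}\,\mathcal D(\mathbf x)\prod_if(x_i)
\]
form a probability density with respect to $\sum_{k\geqslant0}\frac1{k!}\mathrm dV^{\otimes k}$. Write $\E_{\mathbf x}$ for the expectation with respect to this point process.

Its intensity is $\mu$. Indeed, replace $f$ by $(1+\epsilon\psi)f$, with $\psi$ bounded, and differentiate the logarithm of the Fredholm determinant at $\epsilon=0$. This gives
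\[
\E_{\mathbf x}\sum_i\psi(x_i)=\int\psi\,fe^uB^u\dV=\int\psi\,\mu\dV.
\]
The Poisson process with the same intensity has density $\mathsf q(\mathbf x)=e^{-\int\mu}\prod_i\mu(x_i)$. The relative entropy $\E_{\mathbf x}\log(\mathsf p/\mathsf q)$ is nonnegative, and $f/\mu=e^{-u}/B^u$ where $u<0$. Hence
\begin{equation}\label{eq:entropy}
\E_{\mathbf x}[-\log\mathcal D(\mathbf x)]\leqslant\int(1-u-\log B^u)\,\mu\dV-\cL(u).
\end{equation}

Let $G(y)=|y|^{-2\beta}$ for $|y|\leqslant1$ and $G(y)=|y|^{-4}$ for $|y|>1$. This function is integrable on $\C$, and $\log G(\xi)=\beta v^--2v^+$. For fixed $\mathbf x$ with $\mathcal D(\mathbf x)>0$, the density of the Gaussian vector $(\xi(x_i))_i$ is at most $\pi^{-k}\mathcal D(\mathbf x)^{-1}\prod_iB(x_i)$. Therefore
\[
\log\E\prod_iG(\xi(x_i))\leqslant C_\beta k-\log\mathcal D(\mathbf x).
\]
By H\"older's inequality, $\log\E\exp(\E_{\mathbf x}H)\leqslant\E_{\mathbf x}\log\E\exp H$. Take $H=\sum_i\log G(\xi(x_i))$, and use $\E_{\mathbf x}k=\int\mu\dV$ together with \eqref{eq:entropy}.
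\end{proof}

The measure $\mu\dV$ is carried by the support of $u$. This is why no error term of the size of $\dim\mathcal H_p$ will appear.

\subsection{Exponential moments along the boundary}

\begin{definition}\label{def:cells}
A \emph{system of cells} is a smooth partition of unity $\{\chi_j\}$ on $\Sigma$, together with points $y_j\in\Sigma$, such that $\supp\chi_j$ lies within distance $C_0$ of $y_j$, $\|\chi_j\|_{\mathscr C^2}\leqslant C_0$, and every unit ball contains at most $C_0$ of the points $y_j$. We extend $\chi_j$ to the collar so that it is constant along the normals. Let $Q_j$ be the ball of center $y_j$ and radius $C_0+3$.
\end{definition}

Such systems exist with $C_0$ independent of $p$, and they have $O(A)$ cells. The constants below depend on the system only through $C_0$.

\begin{proposition}\label{prop:moments}
For every $\kappa>0$ there is $C_\kappa$ such that, for $p$ large in terms of $\kappa$ and for every set $I$ of indices,
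\[
\log\E\exp\Big(\kappa\sum_{j\in I}\int_{Q_j}|v|\dV\Big)\leqslant C_\kappa\,\#I.
\]
\end{proposition}

\begin{proof}
Let $m$ be large. Mollifying $-(1-|x|)_+^2$, we get $F\in\mathscr C^\infty_c(\R)$ with $F\leqslant0$, $F(0)<0$, $F''\geqslant-2$, and $F''\geqslant m$ near $0$. Given large constants $K$ and $w$, choose $\chi:X\to[0,1]$ equal to $1$ near $\bigcup_{j\in I}Q_j$, supported within distance $Kw$ of this set, and such that $|\nabla^k\chi|\leqslant C(Kw)^{-k}$ for $k\leqslant3$. Put $u=\chi\,w^2F(t/w)$. Then
\[
\omega_u=\omega+\chi F''(t/w)\,\tfrac\ui2\partial t\wedge\overline\partial t+O_m(1/K+w/R).
\]
The form $\frac\ui2\partial t\wedge\overline\partial t$ has rank one, with nonzero eigenvalue $\frac14$.

Fix $K$ large in terms of $m$, and then $w$ large. For large $p$ we have $\omega_u\geqslant\omega/4$, and Lemma \ref{lm:tian} applies. It shows that $B^u$ is bounded above and below on $X$, and that $\mu\geqslant cm$ on $\bigcup_{j\in I}Q_j$, with $c$ independent of $m$.

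The function $u$ is bounded, and the neighborhood of radius $1$ of its support has volume $O_m(\#I)$. So Proposition \ref{prop:det} gives
\[
\log\E\exp\int(\tfrac12v^--2v^+)\mu\dV\leqslant C_m\,\#I.
\]
The balls $Q_j$ have bounded overlap. Take $m$ large in terms of $\kappa$, and use H\"older's inequality and Corollary \ref{cor:vpm} to control the terms in $v^+$.
\end{proof}

\section{The cubic range: proof of Theorem \ref{thm:cubic}}\label{s:cubic}

In this section $\theta\to\infty$, and $w$ is comparable to $\theta$, so that $1\ll w\ll R$. The upper and lower bounds use the same deformation of the metric, supported in a layer of width about $2w$. We fix a small $\eta>0$, let $p\to\infty$, and finally let $\eta\to0$. The constants $C$ and those implied in $O(\eta)$ do not depend on $\eta$.

\subsection{The optimal profile}

Let
\[
F_0(x)=-2(1-|x|)_+^2,\qquad F_0''=8\delta_0-4\cdot\mathbf 1_{[-1,1]}.
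\]
Then $\int(-F_0)=\frac43$ and $\int(F_0')^2=\frac{32}3$. Let $\varrho\geqslant0$ be a smooth even function of integral $1$ supported in $[-\eta,\eta]$, and put $F=(1-\eta)F_0*\varrho$. Then
\begin{equation}\label{eq:F}
1+\tfrac14F''\geqslant\eta+2(1-\eta)\varrho.
\end{equation}
We take $u=w^2F(x)$, where $x=t/w-2\eta$ or $x=t/w+2\eta$. By Lemma \ref{lm:tian}, uniformly on $X$ and in $\tau\in[0,1]$,
\begin{equation}\label{eq:Bu}
\pi^nB^{\tau u}=1+\tfrac\tau4F''(x)+o(1).
\end{equation}
Insert this in \eqref{eq:L} and integrate by parts. We obtain
\begin{align}
\cL(u)&=\pi^{-n}w^3A\Big(\int(-F)+\tfrac18\int(F')^2+o(1)\Big)=\big(\tfrac83+O(\eta)\big)\pi^{-n}w^3A,\label{eq:Lu}\\
\int(-u)\mu\dV&=\pi^{-n}w^3A\Big(\int(-F)+\tfrac14\int(F')^2+o(1)\Big)=\big(4+O(\eta)\big)\pi^{-n}w^3A.\label{eq:umu}
\end{align}
In the second line, the factor $1-e^u$ in $\mu$ changes the integral by only $O_\eta(wA)$, since $|u|e^u\leqslant1$.

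\subsection{Upper bound}

Take $w=\pi\theta$ and $x=t/w-2\eta$, and put $W=\{|t|\leqslant2w\}$.

Let $\Phi_1:\R\to[0,1]$ be smooth, equal to $1$ on $]-\infty,-2\eta]$ and to $0$ on $[-\eta,\infty[\,$. The step $\phi=\Phi_1(x)$ satisfies $\phi\geqslant\mathbf 1_{\{t<0\}}$. Since $\cN\geqslant0$, formula \eqref{eq:step} gives
\[
4\pi Y\leqslant C\eta wA+\frac1{w^2}\int v\,\Phi_1''(x)\dV+\frac{C_\eta}{wR}\int_W|v|\dV.
\]
Let $\Phi$ be the convolution of $\min(1,(1-x)_+)$ with $\varrho$, so that $\Phi''(x)=\varrho(x-1)-\varrho(x)$. The function $\Psi=\Phi-\Phi_1$ is nonnegative and compactly supported, and $\int\Psi=\frac12+O(\eta)$. Adding the inequality of Lemma \ref{lm:normal}, we get
\begin{equation}\label{eq:determ}
4\pi Y\leqslant(2+C\eta)wA+\frac1{w^2}\int v^-\varrho(x)\dV+\frac{C_\eta}{w^2}\int_Wv^+\dV+\frac{C_\eta}{wR}\int_W|v|\dV.
\end{equation}

Let $\epsilon>0$ be small in terms of $\eta$. Apply Corollary \ref{cor:vpm} with $\kappa=3/\epsilon$, and then Chebyshev's inequality. Outside an event of probability at most $2e^{-2w^3A}$, we have
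\begin{equation}\label{eq:good}
\int_Wv^+\dV\leqslant\epsilon w^3A,\qquad\int_Wv^-\dV\leqslant Cw^3A.
\end{equation}
Suppose that \eqref{eq:good} holds and $Y\geqslant\theta A$. Then $4\pi Y\geqslant4wA$, and \eqref{eq:determ} yields
\[
\int v^-\varrho(x)\dV\geqslant(2-C\eta)w^3A.
\]
On the support of $\varrho(x)$ we have $u\leqslant-w^2$. So \eqref{eq:F} and \eqref{eq:Bu} give $\mu\geqslant(2-C\eta)\pi^{-n}\varrho(x)$ for large $p$. Also $\mu\leqslant C_\eta\mathbf 1_W$. With $\beta=1-\eta$, it follows that
\begin{equation}\label{eq:forced}
\int(\beta v^--2v^+)\mu\dV\geqslant(4-C\eta)\pi^{-n}w^3A.
\end{equation}

On the other hand, $\log B^u$ is bounded and $\int\mu\dV=O_\eta(wA)$. By Proposition \ref{prop:det}, \eqref{eq:Lu} and \eqref{eq:umu},
\[
\log\E\exp\int(\beta v^--2v^+)\mu\dV\leqslant\big(\tfrac43+C\eta\big)\pi^{-n}w^3A.
\]
By Chebyshev's inequality, the event \eqref{eq:forced} has probability at most $\exp(-(\frac83-C\eta)\pi^{-n}w^3A)$. Since $\frac83\pi^{-n}<2$, the exceptional event is negligible in comparison. This proves the upper bound.

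\subsection{Lower bound}

Now take $w=(1+\sqrt\eta)\pi\theta$ and $x=t/w+2\eta$. Let $\P^u$ be the law of the Gaussian section associated with the norm $\int|s|^2e^{-u}\dV$. Choose an orthonormal basis of $\mathcal H_p$ which diagonalizes $1+T_u$, with eigenvalues $\tau_j\geqslant1$. In the corresponding coordinates,
\[
\frac{\mathrm d\P^u}{\mathrm d\P}=\prod_j\tau_je^{-(\tau_j-1)|a_j|^2}\leqslant e^{\cL(u)}.
\]
In case (F) the product converges because $T_u$ is of trace class. Hence
\[
\P(Y\geqslant\theta A)\geqslant e^{-\cL(u)}\,\P^u(Y\geqslant\theta A).
\]
In view of \eqref{eq:Lu}, it remains to show that the last probability tends to $1$. Here $Y$, $v$ and $\widetilde\cN$ keep their definitions in terms of the original ensemble.

Under $\P^u$, the variable $v-u-\log(B^u/B)$ has, at each point, the law of $\log|a_1|^2$. Thus $\E^u|v-u|\leqslant C_\eta$, by \eqref{eq:Bu}. Let $\Phi_2$ be smooth and nonincreasing, equal to $1$ on $]-\infty,\eta]$ and to $0$ on $[2\eta,\infty[\,$. The step $\phi=\Phi_2(x)$ satisfies $\phi\leqslant\mathbf 1_{\{t<0\}}$, so
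\[
4\pi Y\geqslant\int u\,\Delta\phi\dV+\int(v-u)\Delta\phi\dV-C\eta wA.
\]
The second integral has $L^1(\P^u)$ norm $O_\eta(A/w)$. Since $F'\geqslant4-C\eta$ on $[\eta,2\eta]$, the first one satisfies
\[
\int u\,\Delta\phi\dV=-\int\langle\nabla u,\nabla\phi\rangle\dV\geqslant(4-C\eta)wA.
\]
For small $\eta$ we have $(4-C\eta)w>4\pi\theta(1+\eta)$. Markov's inequality now gives $\P^u(Y\geqslant\theta A)\to1$, and the proof of Theorem \ref{thm:cubic} is complete.\qed

\section{Localization along the boundary}

In this section we replace $Y$ by a sum of bounded variables, each of which depends on finitely many values of the section in one cell. We then remove the correlations between distant cells. Both steps are controlled by one parameter $D\geqslant1$ and cost $O(e^{-D}A)$ on the exponential scale.

\subsection{Approximation by bounded local variables}

Fix a system of cells, and put $\delta=e^{-D^2}$ and $\epsilon=\delta^3$. Fix a smooth function $\Phi:\R\to[0,1]$, equal to $1$ on $]-\infty,-1]$ and to $0$ on $[1,\infty[\,$. Put $\phi_\delta=\Phi(t/\delta)$ and
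\[
g_j=\tfrac1{4\pi}\chi_j\Delta\phi_\delta,\qquad Y_j=\int v\,g_j\dV.
\]
Since $\nabla\chi_j$ is orthogonal to $\nabla t$, the function $g_j$ is a divergence, so $\int g_j\dV=0$. By \eqref{eq:step},
\begin{equation}\label{eq:Ysum}
\Big|Y-\sum_jY_j\Big|\leqslant C\delta A+\sum_jW_j,\qquad W_j=\cN\big(\{\chi_j>0,\ |t|<\delta\}\big).
\end{equation}

With $\psi=\phi_\delta-\phi_1$, we have $4\pi g_j=\chi_j\Delta\phi_1-\psi\Delta\chi_j+\Delta(\chi_j\psi)$. By \eqref{eq:PL}, the last term contributes $\int\chi_j\psi\,\mathrm d\widetilde\cN$ to $Y_j$. Testing \eqref{eq:PL} against a cutoff function supported in $Q_j$, we get, uniformly in $\delta$,
\begin{equation}\label{eq:Mj}
|Y_j|+W_j\leqslant M_j:=C+C\int_{Q_j}|v|\dV.
\end{equation}

Split the support of $g_j$ into at most $C\epsilon^{-2n}$ Borel sets $P_{j,a}$ of diameter at most $\epsilon$. Choose a point $x_{j,a}\in P_{j,a}$ and a unit frame of $L^p$ there. Let $\gamma_{j,a}$ be standard complex Gaussian variables, independent of each other and of $\bS$. We define
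\[
G_{j,a}=\xi(x_{j,a})+\epsilon\gamma_{j,a},\qquad
Y_j'=\sum_a\Big(\int_{P_{j,a}}g_j\dV\Big)\log|G_{j,a}|^2.
\]
Let $\widehat Y_j=\max(-D,\min(D,Y_j'))$ and $\widehat Y=\sum_j\widehat Y_j$. Because $\int g_j\dV=0$, the variables $\widehat Y_j$ do not change when the vector $G=(G_{j,a})$ is multiplied by a nonzero constant.

\begin{proposition}\label{prop:approx}
For every $\kappa>0$ there is $C_\kappa$ such that, for $p$ large in terms of $\kappa$ and for all $D\geqslant1$,
\[
\log\E\exp\big(\kappa|Y-\widehat Y|\big)\leqslant C_\kappa e^{-D}A.
\]
\end{proposition}

\begin{proof}
Put $W_j'=|Y_j-Y_j'|$, and color the balls $Q_j$. We claim that, for every set $I$ of indices of one color,
\begin{equation}\label{eq:products}
\E\prod_{j\in I}W_j\leqslant(C\delta)^{\#I},\qquad\E\prod_{j\in I}W_j'\leqslant(C\delta)^{\#I}.
\end{equation}
The first inequality is Lemma \ref{lm:sparse}(ii).

For the second, choose for each $j\in I$ an index $a$ and a point $x\in P_{j,a}$, and put $\alpha_j=|\xi(x)|$ and $\beta_j=|G_{j,a}|$. Then
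\[
\big|\log\alpha_j^2-\log\beta_j^2\big|\leqslant2|\alpha_j-\beta_j|\,(\alpha_j^{-1}+\beta_j^{-1}).
\]
The difference $|\alpha_j-\beta_j|$ is at most $\epsilon$ times the sum of $|\gamma_{j,a}|$ and the mean of $|\nabla\xi|$ on the geodesic from $x$ to $x_{j,a}$. By Jensen's inequality and Lemma \ref{lm:sparse}(i),
\[
\E\prod_{j\in I}|\alpha_j-\beta_j|^3\leqslant(C\epsilon^3)^{\#I}.
\]
Next, expand $\prod_j(\alpha_j^{-3/2}+\beta_j^{-3/2})$. Each of the $2^{\#I}$ terms involves one Gaussian variable in each ball, and the covariance matrix of these variables lies between $c\,\mathrm{Id}$ and $C\,\mathrm{Id}$. So the product has expectation at most $C^{\#I}$. H\"older's inequality with exponents $3$ and $\frac32$ gives
\[
\E\prod_{j\in I}\big|\log\alpha_j^2-\log\beta_j^2\big|\leqslant(C\epsilon)^{\#I}.
\]
Integrate over the points $x$, using $|g_j|\leqslant C\delta^{-2}$. This proves \eqref{eq:products}.

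By \eqref{eq:Ysum} and \eqref{eq:Mj},
\[
|Y-\widehat Y|\leqslant C\delta A+\sum_j\big(2(M_j-D)_++\min(2D,W_j)+\min(2D,W_j')\big).
\]
By H\"older's inequality, it suffices to treat each of the three sums over one color, with $\kappa$ replaced by a constant $\kappa'\geqslant1$.

For the first sum, use $e^{\kappa'(M_j-D)_+}\leqslant1+e^{-\kappa'D}e^{\kappa'M_j}$ and expand the product over $j$. By Proposition \ref{prop:moments}, its expectation is at most $(1+C_{\kappa'}e^{-D})^{CA}$.

For the other two, use $e^{\kappa'\min(2D,W)}\leqslant1+\kappa'e^{2\kappa'D}W$ and expand again. By \eqref{eq:products}, the expectation is at most $(1+C\kappa'e^{2\kappa'D}\delta)^{CA}$. Finally, $e^{2\kappa'D}\delta\leqslant C_{\kappa'}e^{-D}$.
\end{proof}

\subsection{Removing distant correlations}

Let $\mathsf C$ be the covariance matrix of $G$, written in blocks indexed by pairs of cells. Choose any symmetric set of pairs $(i,j)$ with $\dist(y_i,y_j)>D^3$, and let $\mathsf C'$ be obtained from $\mathsf C$ by replacing the corresponding blocks by zero.

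\begin{proposition}\label{prop:decouple}
There is $D_0$ such that, for $D\geqslant D_0$, the matrix $\mathsf C'$ is positive definite. If $\E'$ denotes the expectation when $G$ has covariance $\mathsf C'$, then every nonnegative measurable function $H$ of $(\widehat Y_j)_j$ satisfies
\[
\exp(-e^{-D}A)\,\E'[H]\leqslant\E[H]\leqslant\exp(e^{-D}A)\,\E'[H].
\]
\end{proposition}

\begin{proof}
The dimension of $G$ is $d\leqslant C\epsilon^{-2n}A$, and $\mathsf C\geqslant\epsilon^2\mathrm{Id}$ because of the added noise. By \ref{K2} and Schur's test, $\|\mathsf C-\mathsf C'\|\leqslant C\epsilon^{-2n}e^{-cD^3}$. Thus
\[
(1-\eta)\mathsf C\leqslant\mathsf C'\leqslant(1+\eta)\mathsf C,\qquad\eta=C\epsilon^{-2n-2}e^{-cD^3}.
\]
Since $\epsilon=e^{-3D^2}$, for large $D$ we have $\eta\leqslant\frac12$ and $3\eta d\leqslant e^{-D}A$.

The Gaussian density with covariance $\mathsf C'$ is at most $(\frac{1+\eta}{1-\eta})^d\leqslant e^{3\eta d}$ times the one with covariance $(1+\eta)\mathsf C$. Likewise, the density with covariance $\mathsf C$ is at most $e^{3\eta d}$ times the one with covariance $(1-\eta)^{-1}\mathsf C'$. The scalar factors do not affect the law of $(\widehat Y_j)_j$.
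\end{proof}

\section{The Gaussian and surface ranges}

In this section we apply the localization twice, first with $D$ depending on $\lambda$ and then with $D$ fixed. At the end we combine the three ranges.

We use the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} in the following form. Suppose that $b_p\to\infty$ and that $b_p^{-1}\log\E e^{\lambda Z_p}$ converges, for all $\lambda\in\R$, to a finite differentiable function. Then $Z_p/b_p$ satisfies the large deviation principle with speed $b_p$, and its rate function is the Legendre transform of the limit.

Note also that \eqref{eq:Ysum}, \eqref{eq:Mj} and Proposition \ref{prop:moments} give, for each $\kappa>0$ and large $p$,
\begin{equation}\label{eq:Ymoment}
\log\E e^{\kappa|Y|}\leqslant C_\kappa A.
\end{equation}

\subsection{Small parameters: proof of Theorem \ref{thm:gauss}}\label{ss:gauss}

Let $\lambda_0>0$ be small and put $D=3\log(1/\lambda_0)$. Form $\mathsf C'$ by removing all blocks with $\dist(y_i,y_j)>D^3$. Under $\E'$, the variables $\widehat Y_j$ then have a dependency graph of degree at most $CD^{6n}$, and they are bounded by $D$.

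By \cite[Theorem 9.1.7]{FMN}, a sum of $N$ variables bounded by $D$, with a dependency graph of degree at most $m$, has cumulants
\[
|\kappa_r|\leqslant2^{r-1}r^{r-2}N(m+1)^{r-1}D^r.
\]
Summing the cumulant series of $\widehat Y$, we obtain $|\kappa_2|\leqslant D^CA$ and
\[
\big|\log\E'e^{\lambda\widehat Y}-\kappa_1\lambda-\tfrac12\kappa_2\lambda^2\big|\leqslant D^C\lambda_0^3A\qquad(|\lambda|\leqslant2\lambda_0).
\]
By Proposition \ref{prop:decouple}, the same holds with $\E$ in place of $\E'$, since $e^{-D}=\lambda_0^3$.

Let $q=(1-\lambda_0)^{-1}$. For $|\lambda|\leqslant\lambda_0$, H\"older's inequality and Proposition \ref{prop:approx} with $\kappa=1$ give
\[
q\log\E e^{\lambda\widehat Y/q}-C\lambda_0^3A\leqslant\Lambda_p(\lambda)\leqslant q^{-1}\log\E e^{q\lambda\widehat Y}+C\lambda_0^3A.
\]
Consequently there are numbers $\kappa_1(\lambda_0)$ and $\kappa_2(\lambda_0)$, depending also on $p$, such that
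\begin{equation}\label{eq:quad}
\big|\Lambda_p(\lambda)-\kappa_1(\lambda_0)\lambda-\tfrac12\kappa_2(\lambda_0)\lambda^2\big|\leqslant C\lambda_0^{5/2}A\qquad(|\lambda|\leqslant\lambda_0).
\end{equation}

For fixed large $p$, this holds for all small $\lambda_0$ with the same constant. Comparing \eqref{eq:quad} for $\lambda_0$ and $\lambda_0/2$, we find
\[
|\kappa_i(\lambda_0)-\kappa_i(\lambda_0/2)|\leqslant C\lambda_0^{5/2-i}A,\qquad i=1,2.
\]
The function $\Lambda_p$ is smooth near $0$, by \eqref{eq:Ymoment}. So \eqref{eq:quad} also shows that $\kappa_1(\lambda_0)\to\E[Y]=0$ and $\kappa_2(\lambda_0)\to\Var[Y]$ as $\lambda_0\to0$. Summing over dyadic scales gives
\[
|\kappa_1(\lambda_0)|\leqslant C\lambda_0^{3/2}A,\qquad|\kappa_2(\lambda_0)-\Var[Y]|\leqslant C\lambda_0^{1/2}A.
\]
Now take $\lambda_0=|\lambda|$ in \eqref{eq:quad}.\qed

\subsection{The flat model: proof of Theorem \ref{thm:surface}}\label{ss:surface}

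Fix an integer $D\geqslant D_0$ and put $\ell=D^5$. The model is the Gaussian field on $\C^n$ with covariance $\pi^{-n}e^{z\cdot\overline{z'}}$ and weight $|z|^2$, together with the hyperplane $\{\operatorname{Re}z_1=0\}\cong\R^{2n-1}$.

\emph{Step 1: independent blocks.} By Vitali's covering theorem, all but $o(A)$ of the area of $\Sigma$ can be covered by disjoint geodesic balls of $\Sigma$ whose radii tend to infinity but are $o(R)$. In each ball take normal coordinates of $\Sigma$ associated with a unitary frame whose first vector is $\nabla t$. Keep the cubes of the grid of side $\ell$ which lie in the ball.

We obtain $(1+o(1))A\ell^{1-2n}$ cubes with disjoint interiors. In suitable holomorphic normal coordinates, each cube and its normal collar converge smoothly to the cube $[0,\ell]^{2n-1}$ of the model and its collar. The convergence is uniform over the cubes.

Fix a $\mathbb Z^{2n-1}$-periodic system of cells in the model. The \emph{core} of the model cube consists of the cells whose support lies in the cube, at distance at least $2D^3$ from its boundary. For these cells, fix pieces $P_{j,a}$ of diameter at most $\epsilon/2$ and points $x_{j,a}$. Transport these data to every cube in $\Sigma$.

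Complete the core cells to a partition of unity by adding the nonzero functions $(1-\sum_{\rm core}\chi_j)\chi_i'$, where $\{\chi_i'\}$ is any fixed system of cells. The result is a system of cells whose constant $C_0$ does not depend on $D$. At most $(CD^3/\ell+o(1))A$ of its cells lie outside the cores.

Let $Z^{(k)}$ be the sum of the $\widehat Y_j$ over the core of the $k$-th cube, and put $Z=\sum_kZ^{(k)}$. Since $|\widehat Y_j|\leqslant D$, Proposition \ref{prop:approx} gives, for every $\kappa>0$,
\begin{equation}\label{eq:YZ}
\limsup_{p\to\infty}A^{-1}\log\E e^{\kappa|Y-Z|}\leqslant C_\kappa/D.
\end{equation}

Form $\mathsf C'$ by removing the blocks that join the cores of different cubes. Under $\E'$ the variables $Z^{(k)}$ are independent, and each keeps its original law. They are uniformly bounded. By \ref{K3} they converge in law, uniformly in $k$, to the variable $Z_D$ built in the same way in the model. Therefore
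\begin{equation}\label{eq:LambdaD}
\lim_{p\to\infty}A^{-1}\log\E'e^{\lambda Z}=\Lambda^{(D)}(\lambda):=\ell^{1-2n}\log\E e^{\lambda Z_D}.
\end{equation}
The function $\Lambda^{(D)}$ is smooth. It does not depend on $X$, $L$, $h$, $U$, or on the choice of the side of $\Sigma$.

\emph{Step 2: existence of the limit.} Let $\overline\Lambda$ and $\underline\Lambda$ be the upper and lower limits of $\Lambda_p/A$. The functions $\Lambda_p/A$ are convex and, by \eqref{eq:Ymoment}, locally uniformly bounded. So both limits are continuous. For $q>1$, H\"older's inequality, \eqref{eq:YZ}, \eqref{eq:LambdaD} and Proposition \ref{prop:decouple} give
\[
q\,\overline\Lambda(\lambda/q)\leqslant\liminf_{D\to\infty}\Lambda^{(D)}(\lambda)\leqslant\limsup_{D\to\infty}\Lambda^{(D)}(\lambda)\leqslant q^{-1}\underline\Lambda(q\lambda).
\]
Letting $q\to1$, we see that
\[
\Lambda:=\overline\Lambda=\underline\Lambda=\lim_{D\to\infty}\Lambda^{(D)}.
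\]
Hence $\Lambda$ depends only on $n$. It is even, because changing the side of $\Sigma$ changes $Y$ into $-Y$.

\emph{Step 3: the tails.} For $\theta>0$, Chebyshev's inequality gives
\begin{equation}\label{eq:chernoff}
\limsup_{p\to\infty}A^{-1}\log\P(Y\geqslant\theta A)\leqslant-J_n(\theta).
\end{equation}
The left side is finite for all large $\theta$. Otherwise a diagonal sequence $(\theta_k,p_k)$, with $\theta_k\to\infty$ and $p_k\geqslant\theta_k^4$, would contradict Theorem \ref{thm:cubic}. So the even convex function $J_n$ is finite everywhere, and $\Lambda(\lambda)/|\lambda|\to\infty$ as $|\lambda|\to\infty$. The convex functions $\Lambda^{(D)}$ converge locally uniformly to $\Lambda$. It follows that their Legendre transforms $J^{(D)}$ converge pointwise to $J_n$.

For $\eta>0$ we have
\[
\P(Y\geqslant\theta A)\geqslant\P\big(Z>(\theta+\eta)A\big)-\P\big(|Y-Z|>\eta A\big).
\]
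By \eqref{eq:LambdaD}, the G\"artner--Ellis theorem and Proposition \ref{prop:decouple}, the first term on the right is at least
\[
\exp\big(-A\,(J^{(D)}(\theta+2\eta)+e^{-D}+o(1))\big).
\]
By \eqref{eq:YZ}, the second term is at most $\exp(-A(\kappa\eta-C_\kappa/D-o(1)))$. Choose $\kappa$ with $\kappa\eta>J_n(\theta+2\eta)+1$. Then the second term is negligible for large $D$. Letting $p\to\infty$, then $D\to\infty$, and then $\eta\to0$, we obtain the lower bound matching \eqref{eq:chernoff}.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}

Let $J_n$ be the function of Theorem \ref{thm:surface}. Applying Theorem \ref{thm:gauss} and \eqref{eq:var} in case (C), we get
\[
\Lambda(\lambda)=\tfrac12\sigma_n^2\lambda^2+O(|\lambda|^{5/2}).
\]
Since $\Lambda$ is the same in both cases, Theorem \ref{thm:gauss} shows in turn that \eqref{eq:var} also holds in case (F). The expansion of the convex function $\Lambda$ gives $J_n(\theta)\sim\theta^2/(2\sigma_n^2)$ at $0$, and therefore $J_n>0$ away from $0$.

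Let $\theta_k\to\infty$. By Theorem \ref{thm:surface}, we can choose $p_k\geqslant\theta_k^4$ so large that
\[
\big|A_{p_k}^{-1}\log\P(Y_{p_k}\geqslant\theta_kA_{p_k})+J_n(\theta_k)\big|\leqslant1.
\]
Theorem \ref{thm:cubic} then gives $J_n(\theta_k)\sim\frac83\pi^{3-n}\theta_k^3$. This proves \eqref{eq:Jasym}.

To prove \eqref{eq:main}, we may pass to a subsequence along which $\theta_p$ has a limit in $[0,\infty]$.

If the limit is infinite, the claim is Theorem \ref{thm:cubic} together with \eqref{eq:Jasym}. If the limit is finite and positive, the claim follows from Theorem \ref{thm:surface}, the monotonicity of the tails, and the continuity of $J_n$.

If the limit is $0$, put $b_p=\theta_p^2A_p$, which tends to infinity. By Theorem \ref{thm:gauss},
\[
b_p^{-1}\Lambda_p(\theta_p\lambda)\to\tfrac12\sigma_n^2\lambda^2\qquad\text{for every }\lambda\in\R.
\]
The G\"artner--Ellis theorem, applied to $\theta_pY_p$, gives $\log\P(\pm Y_p\geqslant\theta_pA_p)\sim-b_p/(2\sigma_n^2)$. By \eqref{eq:Jasym}, this is \eqref{eq:main}.\qed

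\end{document}
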